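\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ph}{\varphi}
\newcommand{\ps}{\psi}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\wedge}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\N}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\Lie}{\mathcal L}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\real}{Re}

\begin{document}

\title{Compact $\G$ manifolds with conical singularities\\ modelled on the cone over $\CP^3$}
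\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact space with holonomy $\G$ whose singular set consists of two points, both modelled on the Bryant--Salamon cone over $\CP^3$. It can be desingularized by glueing in two copies of $\Lambda^2_-(S^4)$.

The main new ingredient is a complete $\G$ space which interpolates between this cone and the product of a line with the conifold. We obtain it by reducing the $\mathrm{SO}(4)$-invariant torsion-free condition to a scalar maximal surface equation, which we solve using barriers. Two copies of this space are then glued into a twisted connected sum with a circle of nodes, at the zeros of the obstruction to keeping that circle singular.
\end{abstract}

\section{Introduction}

Karigiannis~\cite{K} showed how to desingularize a compact $\G$ manifold with isolated conical singularities (ICS), and Karigiannis--Lotay~\cite{KL} developed the deformation theory of such spaces. Neither paper had a compact example to work with, and the lack of one is still recorded in~\cite{FHN2}. The cone $\cC$ over the nearly K\"ahler $\CP^3$, found in~\cite{BS}, is of particular interest. It is the simplest singularity expected to support a chiral fermion in M-theory~\cite{AW,AcW}, and it is the one predicted by Joyce--Karigiannis~\cite{JK} at the zeros of their resolution data. We prove that it occurs in a compact space.

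\medskip
\noindent{\bf Main Theorem.} (Theorem~\ref{main})
\emph{There exists a compact $\G$ manifold $M$ with isolated conical singularities which has holonomy exactly $\G$ and exactly two singular points, both with cone $\cC$. It satisfies the topological conditions of~\cite{K}. Hence it is the limit of a family of smooth compact manifolds with holonomy $\G$, in which two copies of $\Lambda^2_-(S^4)$ shrink to points.}
\medskip

A glueing construction needs a local model which contains the singularity and is asymptotic to something that can be found in a compact space. For the cone over $S^3\times S^3$ such a model was obtained by Foscolo--Haskins--Nordstr\"om~\cite{FHN1}, using ordinary differential equations. For $\cC$ we know of no earlier complete example other than the cone itself, and $\mathrm{Sp}(2)$ symmetry produces none. Our model $W$, given by Theorem~\ref{model}, has cohomogeneity two. Far from its singular point it is a family of small resolutions of the conifold, parametrized by $t\in\R$, in which the signed area of the exceptional curve is linear in $t$. Thus the cone $\cC$ appears where the family passes through a flop.

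The compact geometry comes from the twisted connected sum~\cite{Ko,CHNP}. Chen~\cite{Ch} studied this construction for a building block with nodes. He found an infinite-dimensional obstruction to obtaining circles of singularities, and proposed that a further glueing should give isolated singularities, with link $S^3\times S^3$. We follow the spirit of this proposal with a different model. In our example the obstruction forces the node to be resolved, by an amount which varies like $\sin kt$ around the circle. We insert $W$ at the two zeros.

Some other ideas have precedents. Maximal submanifolds arise from $\G$ structures in work of Baraglia~\cite{Ba} and Donaldson~\cite{Do}. Invariant forms on $S^2\times S^3$ were used by Foscolo--Haskins~\cite{FH} to study nearly K\"ahler manifolds. K\"ahler analogues of $W$, which join a cone to a cone with singular link, are constructed in~\cite{CR,LaM} by means of the complex Monge--Amp\`ere equation.

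The paper is organized as follows. Section~\ref{sec2} treats invariant $\G$ structures and differential forms on the cones we need. Section~\ref{sec3} carries out the glueing, assuming three results whose proofs are postponed. These are the existence of $W$ (Section~\ref{sec4}), the properties of the twisted connected sum (Section~\ref{sec5}), and a uniform linear estimate (Section~\ref{sec6}).

\medskip
\noindent{\bf Conventions.} We write $A\lesssim B$ if $A\le CB$ for a uniform constant $C$, and $A\asymp B$ if also $B\lesssim A$. Each of our $7$-manifolds has a function $\ell$ giving its local length scale. For forms on it, $O(f)$ also bounds the scale-invariant $C^{0,1/2}$ norm on balls of radius $c\ell$. A form on a cone has \emph{rate} $\lambda$ if it is homogeneous with norm proportional to $r^\lambda$. We use the standard asymptotic expansions for elliptic equations on conical and cylindrical ends~\cite{LM} without further comment.

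\subsection{Review of $\G$ manifolds}

A positive $3$-form $\ph$ determines a metric and a $4$-form $\Theta(\ph)=*\ph$, and is torsion-free if both forms are closed. For a $3$-form $\xi$ define a function $f(\xi)$ and a $1$-form $b(\xi)$ by $f\ph=\frac73\pi_1\xi$ and $b\w\ph=2*\pi_7\xi$. Then by~\cite[\S10.3]{J},
\begin{equation}\label{Theta}
\Theta(\ph+\xi)=\Theta(\ph)+f\,\Theta(\ph)+b\w\ph-*\xi+Q(\xi),
\end{equation}
where $Q$ is smooth and vanishes to second order. If $\ph$ is closed then $d\Theta(\ph)\in\Omega^5_{14}$. If $\ph$ is torsion-free and $\beta\in\Omega^2_{14}$ is coclosed, then $d\beta\in\Omega^3_{27}$. As in~\cite{K}, a singular point is \emph{conical} if in some chart $\ph$ converges to a $\G$ cone at a positive polynomial rate, with all derivatives.

\section{$\G$ manifolds modelled on the conifold}\label{sec2}

\subsection{Invariant $\G$ structures}

Let $e_i,f_i$ be left-invariant coframes on two copies of $\mathrm{SU}(2)$, with $de_1=-e_2\w e_3$ and so on. Put $e=e_1+ie_2$ and $f=f_1+if_2$. On $Y=\mathrm{SU}(2)^2/\Delta\mathrm U(1)\cong S^2\times S^3$ we have the invariant forms
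\[
\eta=e_3-f_3,\quad \omega_0=e_{12}+f_{12},\quad \omega_1=e_{12}-f_{12},\quad \omega_2+i\omega_3=-i\,e\w\bar f .
\]
They satisfy $d\eta=-\omega_1$, $d\omega_0=0$, $d\omega_2=\eta\w\omega_3$ and $d\omega_3=-\eta\w\omega_2$. The $\omega_i$ are orthogonal under the wedge product, with $\omega_1^2=\omega_2^2=\omega_3^2=-\omega_0^2=:2\nu$.

Let $(\Sigma,g)$ be an oriented surface with positive functions $x,s$ and a map $n$ to the hyperbolic plane $H^2=\{n_0^2-n_1^2-n_2^2=1,\ n_0>0\}$. Let $N_0,N_1,N_2$ be $1$-forms with
\begin{equation}\label{gram}
\langle N_i,N_j\rangle=n_in_j+\mathrm{diag}(-1,1,1)_{ij},\qquad N_1\w N_2=n_0\vol .
\end{equation}
Throughout we write
\[
w=x/s,\qquad \ell=s/w,\qquad \tau=\ell/w,\qquad p=s^2/2,\qquad X=x^2/2 .
\]
These data define a $\G$ structure on $\Sigma\times Y$:
\begin{equation}\label{forms}
\begin{aligned}
\ph&=s\textstyle\sum_{i=0}^2N_i\w\omega_i+x\,\eta\w\omega_3-w\,\vol\w\eta,\\
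\ps&=s^2\nu-x\textstyle\sum_{i=0}^2*N_i\w\eta\w\omega_i-s\,\vol\w\omega_3,\\
g_\ph&=g+w^2\eta^2+s\big((n_0+n_1)|e|^2+(n_0-n_1)|f|^2-2n_2\real(e\bar f)\big).
\end{aligned}
\end{equation}
For $n=(1,0,0)$ this is the standard form on $\R^3\oplus\R^4$, and the general case follows by a Lorentz transformation of $\omega_0,\omega_1,\omega_2$. Differentiating, we see that it is torsion-free if
\begin{equation}\label{tf}
\begin{gathered}
dx=sN_2,\qquad dp=x*N_1,\qquad d(sN_0)=d(x*N_0)=0,\\
d(sN_1)=-w\,\vol,\qquad d(x*N_2)=s\,\vol .
\end{gathered}
\end{equation}
We define potentials by $dy=sN_0$ and $dv=x*N_0$. Changing the sign of $\omega_0$ in~\eqref{forms} gives another torsion-free structure.

\begin{prop}\label{reduction}
Let $X(v,p)>0$ satisfy $X_p>0$ and $m^2:=X_p^2-X_v^2-2p>0$, and suppose that
\begin{equation}\label{pde}
\N[X]:=X_{pp}-X_{vv}-(X_p\partial_p-X_v\partial_v)\log m-p/X=0 .
\end{equation}
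Then the following data satisfy~\eqref{gram} and~\eqref{tf}:
\[
n=\frac{(X_p,-X_v,m)}s,\quad g=\frac{s^{-2}dX^2+dv^2-dp^2}{x^2n_2^2},\quad *N_0=\frac{dv}x,\quad *N_1=\frac{dp}x,\quad N_2=\frac{dx}s .
\]
\end{prop}
\begin{proof}
Inverting the matrix of $g$ gives~\eqref{gram}, for one choice of orientation. The graph of $X$ is spacelike for the Lorentzian metric $w\,dx^2+w^{-1}(dv^2-dp^2)$, and $g$ is conformal to the induced metric. The area is a multiple of $\int mX^{-1/2}\,dv\,dp$, whose Euler--Lagrange equation is~\eqref{pde}. So the graph is maximal, and its inclusion is harmonic. Using~\eqref{gram}, the three components of the harmonic map equation become
\[
\dv(w^{-1}\nabla v)=0,\qquad \dv(w^{-1}\nabla p)=w,\qquad \dv(w\nabla x)=s .
\]
These are the remaining equations in~\eqref{tf}.
\end{proof}

The principal part of $-\N$ is positive definite. Rescaling the $\G$ structure replaces $X$ by $X^\lambda(v,p)=\lambda^{-6}X(\lambda^4v,\lambda^4p)$. If $X$ is even in $v$, then $v\mapsto-v$ together with $(e,f)\mapsto(\bar f,\bar e)$ defines an isometry $\iota$, with $\iota^*\ph=-\ph$ and $\iota^*\omega_0=-\omega_0$.

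\subsection{Examples}

\begin{ex}[The resolved conifold]
For $a\in\R$ and $u\ge|a|$ put $\sigma=u-|a|$ and
\begin{equation}\label{null}
p=\tfrac12(u^2-a^2),\qquad v=a\sigma,\qquad X_0=\tfrac13\sigma^2(\sigma+3|a|).
\end{equation}
With $a$ fixed, $X=X_0$ and $n=(u,a,0)/s$, we get the product $\R_t\times C_a$, with
\[
\ph=dt\w\big(a\omega_0-d(u\eta)\big)+d(x\omega_2),\qquad \ps=-d\big((p\omega_1+v\omega_0)\w\eta\big)-dt\w d(x\omega_3).
\]
Here $C=C_0$ is the conifold, with radius $r$ given by $x=r^3/18$. For $a\neq0$, $C_a$ is the Candelas--de la Ossa metric on one of the two small resolutions, according to the sign of $a$. We use $x$, or equivalently $r$, as a common coordinate on all the $C_a$. Then $\ell^2\asymp r^2+|a|$.

We also regard $(u,a)$ as coordinates on the wedge $\{|v|<p\}$. Then $X_0$ is a $C^{2,1}$ function there with $dX_0=u\,dp-a\,dv$, so its graph is null.
\end{ex}

\begin{ex}[The cone $\cC$]
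The function $X_1=(p(p^2-v^2))^{1/2}$ solves~\eqref{pde}, as Lemma~\ref{leaves} will show. Put $v=p\cos\phi$ and $p=\rho^4\sin^2\phi/64$. Then $g_\ph$ is the cone with radius $\rho$ over
\[
\tfrac12\big(d\phi^2+\tfrac14\sin^2\phi\,(\eta^2+|e-f|^2)\big)+\tfrac14\big|\cos^2\tfrac\phi2\,e+\sin^2\tfrac\phi2\,f\big|^2 .
\]
This is the nearly K\"ahler metric on the twistor space $\CP^3\to S^4$.
\end{ex}

We need two approximate solutions. If $a=a(t)$ varies, the displayed formulas for $\R\times C_a$ still define closed forms $(\ph^\ad,\ps^\ad)$, the \emph{adiabatic pair}. They are smooth and exact where $a\ne0$, and
\begin{equation}\label{aderr}
\ps^\ad-\Theta(\ph^\ad)=O(|a'|/\ell).
\end{equation}
For $r^2\gg|a|$ we have $u=r^2/6+O(a^2r^{-2})$, $v=ar^2/6+O(a^2)$ and $p=r^4/72+O(a^2)$. So the adiabatic pair is the sum of a closed pair affine in $a$ and the derivative of a pair of size $O(a^2r^{-3})$.

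For $a=\kappa t$ we define the \emph{linear pair}
\[
(\ph^\lin,\ps^\lin)=(\ph_C+\gamma_0,\ \ps_C-*\gamma_0),\qquad \gamma_0=\kappa\,d\big((\tfrac12t^2-\tfrac14r^2)\,\omega_0\big),
\]
where $(\ph_C,\ps_C)$ is the structure on $\R\times C$.

\subsection{Differential forms on cones}

\begin{lemma}\label{rates}
Consider nonzero closed and coclosed forms of rate $\lambda$.
\begin{enumerate}[i)]
\item On $C$, a $2$-form with $-6<\lambda<0$ is a multiple of $\omega_0$. A $3$-form with $-5\le\lambda\le-1$ has $\lambda=-3$, and either it or its Hodge dual is nontrivial in $H^3(Y)$.
\item On $\cC$, a $3$-form with $-4<\lambda\le0$ equals $\Lie_{\nabla h}\ph$, where $h$ is homogeneous of degree $\lambda+2>1$ and $\Delta h$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
On a non-flat Ricci-flat cone of dimension $n$, there are no harmonic functions with rate in $(2-n,0)$ and no harmonic $1$-forms with rate in $(2-n,0]$. Harmonic $1$-forms with rate in $(0,1]$ are sums of gradients and Killing fields. See~\cite[\S7]{CT}.

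i) Apart from those given by $H^*(Y)$, the $2$-forms come from coexact $1$-forms on $Y$ with eigenvalue $(\lambda+2)(\lambda+4)$, which is at least $8$. The $3$-forms come from coexact $2$-forms with eigenvalue $(\lambda+3)^2$. So it suffices to exclude a $3$-form with $-3<\lambda\le-1$.

Its type components are harmonic, so only the primitive $(2,1)$ and $(1,2)$ parts survive, and each is closed and coclosed. The group $H^{2,1}(C\setminus0)\cong H^1(C\setminus0,T)$ is one-dimensional, generated by the smoothing of the node, and dilations act trivially on it. Since $\lambda\ne-3$, the $(2,1)$ part is $\bar\partial$ of a $(2,0)$-form of rate $\lambda+1$. That form is harmonic, and is equivalent to a harmonic $1$-form with rate in $(-2,0]$. So it vanishes.

ii) This is essentially in~\cite{KL}. Up to a constant multiple of $\ph$ the form lies in $\Omega^3_{27}$, so it defines a transverse traceless harmonic tensor. Modulo a Lie derivative, this tensor comes from a transverse traceless eigentensor of the link with Lichnerowicz eigenvalue $\lambda(\lambda+5)+10\le10$; see~\cite{CT,KS}. By~\cite{MS,Sch} the only such eigentensor on $\CP^3$ is $\mathrm{Sp}(2)$-invariant. It does not occur, as we see by averaging, because the only invariant closed and coclosed $3$-form in our range of rates is $\ph$.

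So the form differs from some $\Lie_V\ph$ by an infinitesimal deformation in $\Omega^3_7$. Such a deformation is parallel, hence zero. Now $V$ has constant divergence and zero curl, so it is harmonic. It is therefore a gradient plus a Killing field, and the latter preserves $\ph$.
\end{proof}

For $a(t)=t$ and large $R$, define the \emph{shell} $\cA_R=\{R\le\max(|t|,r)\le2R\}$, with the metric of $\ph^\ad$. It is diffeomorphic to an interval times $\CP^3$.

\begin{lemma}\label{poincare}
Let $2\le b<3$. An exact $3$-form or $4$-form on $\cA_R$ which is $O(\ell^{-b})$ has a primitive which is $O(R\ell^{-b})$, uniformly in $R$.
\end{lemma}
\begin{proof}
Each cap $\{R\le\pm t\le2R\}$ is uniformly equivalent to a product. Integrating first in $t$, and then radially from the exceptional curve, gives a primitive of the required size near the caps. So we may assume that the form is supported in $\{|t|<R\}$, a region which after rescaling has fixed geometry.

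There the form has a primitive with the same kind of support, up to a term $d\chi(t)\w\alpha$. Here $\chi$ is a step function and $\alpha$ is a closed form on $Y$. In degree $4$ this term would be nontrivial in $H^4(\cA_R)$, so it vanishes. In degree $3$ we may take $\alpha$ proportional to $e_{12}$, which extends over the cap $t>0$ and is $O(\ell^{-2})$.
\end{proof}

\section{Construction of the compact $\G$ manifold with ICS}\label{sec3}

\subsection{The two ingredients}

\begin{thm}\label{model}
There is a complete $\mathrm{SO}(4)$-invariant $\G$ space $(W,\ph_W,\ps_W)$ with one singular point, which is conical with cone $\cC$. Its smooth part is diffeomorphic to $\R\times\CP^3$, has bounded geometry at scale $\ell$, and carries the involution $\iota$. Let $d$ be the distance to the singular point.

There is $\e_1>0$ such that for all large $R$, a region of $W$ on which $d\asymp R$ is identified equivariantly with $\cA_R$. With $\vartheta=R/\ell^2$ and $a(t)=t$, this identification satisfies
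\begin{align}
(\ph_W,\ps_W)-(\ph^\ad,\ps^\ad)&=O\big((R^{-\e_1}+\ell/R)\,\vartheta\big),\label{Wad}\\
(\ph_W,\ps_W)-(\ph^\lin,\ps^\lin)&=O\big((R^{-\e_1}+\vartheta)\,\vartheta\big)\quad\text{where }r^2\ge R.\label{Wlin}
\end{align}
\end{thm}

This is proved in Section~\ref{sec4}. By rescaling, and changing the sign of $\omega_0$ if necessary, we get a model for $a(t)=\kappa t$ with any $\kappa\ne0$.

\begin{thm}\label{tcs}
There are $k,\mu>0$, with $\mu$ small, and for each large $T$ a compact $7$-dimensional space $M_T$ with the following properties. It is singular along one circle, which has a neighbourhood $(\R_t/\frac{2\pi}k\mathbb Z)\times\{r<1\}\subset S^1\times C$. It carries closed forms $\ph_T,\ps_T$ and an involution $\iota$ with $\iota^*(\ph_T,\ps_T)=(-\ph_T,\ps_T)$. Near the circle, $\iota$ is the standard involution, with $t\mapsto-t$. There is a number $\kappa\asymp e^{-kT}$ such that:
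\begin{enumerate}[i)]
\item Outside this neighbourhood $M_T$ has bounded geometry and volume $O(T)$, and $\ps_T-\Theta(\ph_T)=O(\kappa^{9/8})$.
\item Inside it, $(\ph_T,\ps_T)=(\ph_++\gamma,\ \ps_+-*\gamma)$. Here $(\ph_+,\ps_+)=(\ph_C,\ps_C)+O(r^\mu)$ is torsion-free, and $\gamma\in\Omega^3_{27}$ is closed and coclosed, with
\[
\gamma=a(t)\,dt\w\omega_0-\tfrac12a'(t)\,r\,dr\w\omega_0+O(\kappa d\,r^{-2+\mu}),\qquad a(t)=\frac\kappa k\sin kt .
\]
The function $d$ is the distance to the nearer of the two zeros of $a$ on the circle.
\item Every class in $H^2(M_T\setminus S^1,\R)$ restricts to zero on the link $Y$.
\end{enumerate}
\end{thm}

This is proved in Section~\ref{sec5}.

\subsection{Construction of the $\G$ structure}

Put $\ell=(r^2+|a|)^{1/2}$ near the circle, and truncate both $d$ and $\ell$ at $1$. Let $\vartheta=\kappa d/\ell^2$ and $R=\kappa^{1-\mu/2}$. Fix $\e_2>0$ much smaller than $\mu\e_1$. All choices below are $\iota$-equivariant.

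\emph{Step 1: resolving the circle where $d\gtrsim R$.} Let $r_1=\kappa^{-\e_2}|a(t)|^{1/2}$. On $\{r_1\le r\le2r_1\}$ we have $\vartheta\asymp\kappa^{2\e_2}$. The pair $(\ph_T,\ps_T)$ differs from the affine part of the adiabatic pair by closed forms of size $O(r^\mu+\kappa/r+\vartheta r^\mu)$. Integrating from $r=0$ gives primitives which are larger by a factor of $r$. The rest of the adiabatic pair has primitives of size $O(r\vartheta^2)$.

Cutting off these primitives, we obtain closed forms equal to $(\ph^\ad,\ps^\ad)$ for $r\le r_1$ and to $(\ph_T,\ps_T)$ for $r\ge2r_1$. Near the circle, the error $\ps-\Theta(\ph)$ is
\[
O(\kappa/\ell)\ \text{ for } r\le r_1,\qquad O(\vartheta^2)\ \text{ for } r\ge2r_1,\qquad O(\vartheta^2+r^\mu+\kappa/r)\ \text{ in between}.
\]
The first bound is~\eqref{aderr}, and the second follows from~\eqref{Theta}. Each is at most a positive power of $\kappa$ times $\vartheta$. For instance, on $\{r\le2r_1\}$ we have $\ell/d\lesssim\kappa^{\mu/4-\e_2}$ and $r^\mu\le\kappa^{\mu/4}$.

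\emph{Step 2: inserting $W$.} Consider the shell $R\le\max(|t|,r)\le2R$ about a zero of $a$, where $a'=\pm\kappa$. After rescaling by $\kappa^{-1}$ this is $\cA_{R/\kappa}$, and $R/\kappa=\kappa^{-\mu/2}$. On the shell $r^\mu/\vartheta\lesssim R^{1+\mu}/\kappa$, which is a positive power of $\kappa$. So for $r\ge r_1$ the pair of Step~1 agrees with the linear pair up to a positive power of $\kappa$ times $\vartheta$.

Using~\eqref{Wlin} for $r\ge r_1$ and~\eqref{Wad} for $r\le r_1$, the pair of Step~1 agrees with the rescaled $(\ph_W,\ps_W)$ to the same accuracy on the whole shell. Both pairs are exact there. For $\ps_W$ this holds because it is bounded near the singular point. So by Lemma~\ref{poincare} we can interpolate between them through closed forms, and replace the inside of the shell by the inner part of $W$.

Call the resulting compact space $M$. On the two copies of $W$ we use their own functions $d$ and $\ell$. We have shown the following.

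\begin{prop}\label{approx}
The space $M$ has two conical singularities with cone $\cC$, and carries closed forms $\ph,\ps$. There is $\e_0>0$, independent of $T$, such that the $3$-form $\chi$ defined by $*\chi=\Theta(\ph)-\ps$ is $O(\kappa^{1+\e_0}d\,\ell^{-2})$. It vanishes for $d\le cR$.
\end{prop}

\subsection{Existence of the torsion-free $\G$ structure}

Fix small $\delta>0$ and $0<\e<\e_0/2$, and define
\[
\varpi=d\,\ell^{-2-\e}\quad(d\ge\kappa),\qquad\qquad \varpi=\kappa^{-1-\e}(d/\kappa)^\delta\quad(d\le\kappa).
\]
Let $\mathcal B$ be the Banach space of $3$-forms $\xi=O(\varpi)$ with $\iota^*\xi=-\xi$. Since $\ell^2\gtrsim\kappa d$ for $d\ge\kappa$, we have $\varpi\lesssim\kappa^{-1-\e}$.

\begin{thm}\label{linear}
For large $T$ there is a linear map $P:\mathcal B\to\mathcal B$, of norm $O(T^{1/2})$, such that
\[
P\zeta=\xi'-\Lie_V\ph,\qquad d\xi'=0,\qquad d^*(\xi'-\zeta)=0 .
\]
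Here $V$ is supported in $\{d\lesssim\kappa\}$. Near each singular point it is the gradient of a function with constant Laplacian.
\end{thm}

This is proved in Section~\ref{sec6}. We can now prove the main result.

\begin{thm}\label{main}
For large $T$, the space $M$ is a compact $\G$ manifold with ICS, with holonomy exactly $\G$ and two singular points with cone $\cC$. It can be desingularized by two copies of $\Lambda^2_-(S^4)$.
\end{thm}
\begin{proof}
We adapt the argument of~\cite[\S10.3]{J}. We have $\|\chi\|\lesssim\kappa^{1+\e_0}$, while pointwise products in $\mathcal B$ cost a factor $\kappa^{-1-\e}$. Since $T\kappa^{\e_0-\e}\to0$, the contraction principle gives a solution of
\[
\xi=P\big(\chi+f(\xi)\chi+*Q(\xi)\big)
\]
with $|\xi|\le\kappa^{\e_0/3}$. The form $\xi$ is closed. By elliptic regularity it is smooth, and $O(d^\delta)$ with all derivatives at the singular points.

Write $\xi=\xi'-\xi_V$ with $\xi_V=\Lie_V\ph$. On the support of $V$ the structure $\ph$ is torsion-free, so linearizing~\eqref{Theta} gives $d*\xi_V=df(\xi_V)\w\ps+db(\xi_V)\w\ph$. Hence
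\begin{equation}\label{bianchi}
d\Theta(\ph+\xi)=df'\w\ps+db'\w\ph,\qquad f'=f(\xi'),\quad b'=b(\xi').
\end{equation}
Near the singular points $f(\xi_V)$ is constant and $b(\xi_V)=0$. So $f'$ and $b'$ are bounded, with derivatives $O(d^{-1})$, and Stokes' Theorem gives
\[
\int db'\w db'\w\ph=0,\qquad \int df'\w db'\w\ps=0 .
\]
The first identity says that $\|\pi_{14}db'\|^2_{L^2}=2\|\pi_7db'\|^2_{L^2}$. The second says that the $\Omega^5_7$ components of the two terms in~\eqref{bianchi} are almost orthogonal. Their sum is almost zero, because $\ph+\xi$ is closed and close to $\ph$. Therefore
\[
\|df'\|_{L^2}+\|db'\|_{L^2}\le o(1)\big(\|df'\|_{L^2}+\|db'\|_{L^2}\big).
\]
So both terms vanish and $\ph+\xi$ is torsion-free. Its holonomy is exactly $\G$, since this is true of its tangent cones.

Let $M'$ be the smooth part of $M$. The restriction $H^2(\CP^3)\to H^2(Y)$ is injective. So by Theorem~\ref{tcs} iii), the image of $H^2(M')$ in the cohomology of the two links is zero. By duality, $H^4(M')$ surjects onto $H^4(\CP^3)^{\oplus2}$. Also $H^3(\CP^3)=0$. These facts imply both topological conditions in the main theorem of~\cite{K}, which therefore applies to the Bryant--Salamon metric on $\Lambda^2_-(S^4)$, of rate $-4$.
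\end{proof}

\begin{rmk}
The last step also shows that in this example the class in $H^2(\CP^3)$ does not extend over $M'$. So we make no claim about a four-dimensional chiral gauge theory, only about the singularities.
\end{rmk}

\section{Construction of the local model}\label{sec4}

In this section we prove Theorem~\ref{model}. We look for an even solution of~\eqref{pde} on the wedge $\{|v|<p\}$ which is close to $X_1$ for small $u$ and close to $X_0$ for large $u$. We put $\zeta=v/p$, and write formulas for $v\ge0$.

\subsection{Barriers}

Write $X=X_0+U$. In the coordinates $(\sigma,a)$, a calculation from~\eqref{null} gives
\begin{equation}\label{m2}
m^2=2U_\sigma+2\sigma^{-2}U_\sigma U_a-\sigma^{-3}(\sigma+2a)U_a^2 .
\end{equation}
Also $X_{0,pp}-X_{0,vv}=2/\sigma$ and $p/X_0=\frac12\partial_\sigma\log X_0$, while $u\partial_p+a\partial_v=\partial_\sigma$.

Suppose that $U=\sigma^3\Upsilon$, with $\Upsilon$ smooth up to $\sigma=0$ and $m^2/\sigma^2>0$. Then the three terms of order $1/\sigma$ in~\eqref{pde} cancel, so $\N[X]$ is a smooth function of the $2$-jet of $\Upsilon$, up to $\sigma=0$. If moreover $\Upsilon=O(\epsilon)$ with two scale-invariant derivatives, and $U_\sigma\asymp\epsilon\sigma^2$, then
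\begin{equation}\label{transport}
u\,\N[X_0+U]=-\tfrac12u\,\partial_\sigma\log(U_\sigma/m_*^2)+O(\epsilon),\qquad m_*^2=\frac{\sigma^2}{u+2a}.
\end{equation}

\begin{lemma}\label{leaves}
For $0<\theta\le1$ let $X_\theta^2=\theta X_1^2+(1-\theta)X_0^2$. Then $m^2\asymp\theta\sigma^2$, and $u\,\N[X_\theta]\asymp-(1-\theta)$.
\end{lemma}
\begin{proof}
We have $X_0^2=\frac29p^3(4-3\zeta^2-\zeta^3)$ and $X_1^2=p^3(1-\zeta^2)$. Put $\bar\theta=1-\theta$ and $D=9(1+\zeta)^2-\bar\theta(1-\zeta)(1+3\zeta)$. Substituting, we find
\[
m^2=\frac{\theta p^4(1-\zeta)^2D}{36X_\theta^2},\qquad
\N[X_\theta]=-\frac{\bar\theta\,p(1-\zeta)}{3DX_\theta}\Big(9+9\zeta-6\zeta^2-\bar\theta(1-\zeta)(1+2\zeta)\Big).
\]
Both $D$ and the last bracket are at least $8$ for $0\le\zeta\le1$. Finally $1-\zeta=\sigma/(u+a)$, $p\asymp u\sigma$ and $X_\theta\asymp u\sigma^2$.
\end{proof}

Let $U_*=\frac34\int_0^\sigma m_*^2\,d\sigma$. This solves~\eqref{transport} to leading order.

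\begin{lemma}\label{barriers}
There are even $C^{2,1}$ functions $X_-$ on the wedge and $X_+$ on $\{u\ge u_0\}$, with spacelike graphs, such that:
\begin{enumerate}[i)]
\item $X_0<X_-<X_1$, $\N[X_-]<0$, and $X_-^\lambda\ge X_-$ for $\lambda\le1$;
\item $X_1-X_-\lesssim u^{\delta_0}\sigma^3$ as $u\to0$, for some $\delta_0>0$;
\item $X_+\ge X_-$, $\N[X_+]>0$, and $X_\pm-X_0=(1+O(u^{-1/10}))\,U_*$ as $u\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $U_*=u^2\Gamma(b)$ with $b=|a|/u$. As a function of $a/u$, the profile $\Gamma$ is Lipschitz but has a corner at $0$. Let $\Gamma_\omega$ be an even smoothing, equal to $\Gamma$ for $b\ge\omega$, with $|\Gamma_\omega-\Gamma|\lesssim\omega$, $|\Gamma_\omega'|\lesssim1$ and $|\Gamma_\omega''|\lesssim1/\omega$.

Consider $U=\epsilon(u)u^3\Gamma_\omega$, with $\epsilon$ small and $\omega=\epsilon^{1/2}$. The smoothing changes the first term of~\eqref{transport} by $O(\omega)$ and the error term to $O(\epsilon/\omega)$. Let a dot denote $u\partial_\sigma$, and put $E=1+\dot\epsilon/\epsilon$ and $\phi=U_*/\dot U_*$. Then
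\[
-2u\,\N[X_0+U]=E+\frac{(E\phi)\dot{}}{1+E\phi}+O(\epsilon^{1/2}).
\]
Since $m_*^2/\sigma$ increases with $\sigma$, we have $\phi\le(1-b)/2$. Hence
\[
1+\dot\phi=2-\phi\Big(1+\frac2{1-b}-\frac1{1+2b}\Big)\ge\frac34 .
\]
It follows that $\N$ has the sign of $-E$, with $|u\N|\gtrsim|E|$, provided that
\begin{equation}\label{Econd}
-\tfrac1{10}\le E\le1,\qquad|\dot E|\le\tfrac1{10}|E|,\qquad|E|\gg\epsilon^{1/2}.
\end{equation}
Taking $\epsilon=u^{-1}(1+u^{-1/10})$ gives $X_+$.

We build $X_-$ in three stages. First take $X_{\theta(u)}$ with $\theta=(1+u^{\delta_0})^{-1}$. The derivatives of $\theta$ change $u\N$ by $O(\delta_0(1-\theta))$, so $\N<0$ by Lemma~\ref{leaves} if $\delta_0$ is small.

Second, once $\theta$ is very small, interpolate linearly from $X_{\theta(u)}-X_0$ to $\theta(u)u^3\Gamma_\omega$. By~\eqref{transport}, the strict inequality we need is linear in $U$ to leading order. So it survives if the cut-off function varies slowly enough in $\log u$. For the same reason $U/u^3$ still decreases along rays.

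Third, let $E$ decrease from about $1-\delta_0$ to $0$, with $E$ proportional to $u^{-1/10}$ at infinity and~\eqref{Econd} holding throughout. Then $u\epsilon$ increases to a positive limit, at the rate $u^{-1/10}$. After rescaling $X_-$, this limit is $1$.
\end{proof}

\subsection{The Dirichlet problem}

We use two results of Bartnik on maximal hypersurfaces in a Lorentzian manifold. First, compact ones lying in a fixed compact set have unit normals in a compact set, provided that their boundaries are uniformly smooth and lie in a level set of a time function~\cite[Theorem 3.1]{B1}. Second, a locally uniform limit of maximal graphs is a smooth spacelike maximal graph, unless it contains a null geodesic. Such a geodesic extends within the limit up to the boundary of the domain~\cite[\S3]{B2}.

\begin{prop}\label{exist}
There is an even solution of~\eqref{pde} on the wedge and a constant $c$ such that $X_-\le X\le X_1$ everywhere, and $X\le X_++c$ for $u\ge u_0$. Moreover
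\begin{equation}\label{mono}
n_0-\zeta n_1\le\frac3{2\tau}.
\end{equation}
\end{prop}
\begin{proof}
We describe surfaces as graphs $z=s^3/3$ over the half-plane $\{(v,X):X>0\}$. The area integrand is then a multiple of
\[
X^{-1/2}\big(1-(3z)^{-2/3}z_v^2-z_X^2\big)^{1/2}.
\]
This is jointly concave in $(z,\nabla z)$, because $z^{-2/3}z_v^2$ is convex. It is strictly concave in $z_X$. So on compact domains the comparison principle holds, and the linearized Dirichlet problem is invertible.

Exhaust the half-plane by smooth compact symmetric domains. On each of them take the boundary values given by $X_-^\lambda$, for $0\le\lambda\le1$, where $X_-^0=X_1$. (We suppress an arbitrarily small smoothing across $v=0$.) By comparison, any solution satisfies $X_-^\lambda\le X\le X_1$. The function $X_-^\lambda(v,p)-X$ is a time function which vanishes on the boundary. So Bartnik's first result and Schauder theory let us use the continuity method to reach $\lambda=1$.

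Choose $c>\sup_{u\le2u_0}(X_1-X_0)$. If $X-X_+$ had a maximum $c'>c$ on the part of the surface with $u\ge u_0$, it would be interior. The surface would touch the graph of $X_++c'$ from below. This is impossible, since $\N[X_++c']>\N[X_+]>0$.

The graphs are locally uniformly Lipschitz, so a subsequence converges. Suppose the limit contained a null geodesic. In the direction of decreasing $p$, it would end at a point with $X=0$ and $p=|v|$. Now $X_0$ is the minimum over $a$ of the functions
\[
G_a=\tfrac13\big((2p+a^2)^{3/2}-|a|^3\big)-av .
\]
Each $G_a-X$ has null gradient, and is nondecreasing along causal curves as $p$ increases. So $X\le X_0$ on the geodesic, contradicting $X\ge X_-$. Hence the limit is smooth and spacelike.

For $\lambda\le1$, the rescaled limit is a solution lying above $X_-^\lambda\ge X_-$. By comparison it lies above each approximating solution, and so above the limit. Differentiating at $\lambda=1$ gives $4vz_v+6Xz_X\ge6z$. Since $|z_v|<s$ and $|v|<p$, this forces $z_X>0$. So $X$ is a function of $(v,p)$, and the inequality becomes~\eqref{mono}.
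\end{proof}

\subsection{Smoothness along the singular orbits}

Let $\Sigma$ be the wedge, with the data of Proposition~\ref{reduction}. Since $X_0<X\le X_1$, we have $\ell^2\asymp u$ and $\tau^2\asymp u/\sigma$, and also $1-|\zeta|\ge\tau^{-2}$. Then~\eqref{mono} gives $n_0-|n_1|+\tau^{-2}|n_1|\le3/(2\tau)$. Together with $n_0^2-n_1^2=1+n_2^2$, this implies
\begin{equation}\label{nbounds}
n_0\asymp\tau,\qquad n_0-|n_1|\asymp\tau^{-1},\qquad n_2\lesssim1 .
\end{equation}
It also shows that $n_1$ has the sign of $v$ when $\tau$ is large. We have
\begin{equation}\label{dw}
dw=N_2-\tau^{-1}*N_1,\qquad d\ell=2*N_1-\tau N_2 .
\end{equation}
So $|dw|\lesssim1$, and $|d\log x|+|d\log s|\lesssim1/w$. In particular, balls of radius $cw$ are relatively compact in $\Sigma$.

\begin{lemma}\label{gauss}
The derivative $B=dn$, measured in the hyperbolic metric, satisfies $|B|\lesssim1/w$.
\end{lemma}
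\begin{proof}
From~\eqref{gram} and~\eqref{tf} we get $dN_i=\ell^{-1}n_1n_i\vol$ and $\dv N_i=-w^{-1}n_2n_i$. So $N$ identifies $T\Sigma$ with $n^*TH^2$ as bundles with connection, and $\nabla N_i=n_iB$. The trace of $B$ is $-n_2/w$ and its skew part is $n_1/\ell$. Both are $O(1/w)$. Therefore the curvature of $\Sigma$ is
\[
-\det B=\tfrac12|B|^2+O(w^{-2}).
\]
Since $d^\nabla B=0$, the tension field $\mathcal T$ of $n$ is a linear combination of the derivatives of the trace and the skew part. Thus $|\nabla\mathcal T|\lesssim w^{-1}(|\nabla B|+|B|^2)+w^{-3}$. The Bochner formula for $n$ now gives $\Delta|B|^2\ge|B|^4-Cw^{-4}$. The curvature is bounded below by $-Cw^{-2}$, so the usual cut-off argument on a ball of radius $cw$ applies.
\end{proof}

\begin{lemma}\label{axis}
The $\G$ structure extends smoothly over two rays of singular orbits $S^2$, where $\tau=\infty$. It has bounded geometry at scale $\ell$ near them. Where $\tau$ is large, it is within $O(\tau^{-1/2})$ of $\R\times C_a$ with $|a|=\ell^2/2$, and $|d\log\ell|\lesssim\tau^{-1/2}/w$.
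\end{lemma}
\begin{proof}
Take $v>0$ and $\tau$ large. Put $A=n_0-n_1$ and $h=\tau A$, so that $h\asymp1$. Let $\mathbf e=A^{-1}*(N_1-N_0)$, which is a unit covector. By~\eqref{gram} there is a unit covector $\mathbf e'\perp\mathbf e$ such that
\[
N_2=\mathbf e+n_2\mathbf e',\qquad *N_1=\frac{1-n_2^2+A^2}{2A}\,\mathbf e+\frac{n_2}A\,\mathbf e',\qquad d(p-v)=hw^3\mathbf e .
\]
Since $X_0<X\le X_1$, the function $q=\log(2(p-v)/w^4)$ is $O(\tau^{-2})$. By Lemma~\ref{gauss}, $|\nabla^2q|\lesssim w^{-2}$. Interpolating on a ball of radius $cw$ gives $|dq|\lesssim\tau^{-1}/w$. This says that $dw-\frac h2\mathbf e=O(\tau^{-1})$. On the other hand, by~\eqref{dw},
\[
2h\big(dw-\tfrac h2\mathbf e\big)=\big(n_2^2-(h-1)^2-A^2\big)\mathbf e+2n_2(h-1)\mathbf e' .
\]
Hence $(h-1)^2+n_2^2\lesssim\tau^{-1}$. It follows that
\[
dw=\tfrac12\mathbf e+O(\tau^{-1/2}),\qquad dy=\pm\tfrac12\ell^2\big(\mathbf e'+O(\tau^{-1/2})\big),\qquad |d\log\ell|\lesssim\tau^{-1/2}/w .
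\]
The last bound is integrable as $w\to0$. Start at a point of a ray $\zeta=\zeta_0$ on which $\tau$ is large, and follow the level curves of $w$ and $y$. We obtain a chart $\{0<w<w_0,\ |y-y_0|<w_0\ell_0^2\}$, on which $\ell$ is almost constant and is H\"older continuous up to $w=0$. These charts cover $\{\zeta>\zeta_0\}$.

The product $\R\times C_a$ satisfies the same estimates in the coordinates $(w,y)$. Use them to identify our chart with a punctured neighbourhood of its singular orbits. By~\eqref{forms} the two structures agree up to $O(\tau^{-1/2})$, when $a$ is the limiting value of $\ell^2/2$. By Lemma~\ref{gauss}, the derivatives of $\ph$ are $O(1/w)$, and the same interpolation improves this to $O(\tau^{-1/4}/w)$.

So $\ph$ extends across $w=0$ as a H\"older continuous form of class $W^{1,2}$, with uniform bounds at scale $\ell$. The set $w=0$ has codimension four, so the metric is weakly Ricci-flat across it. It is therefore smooth in harmonic coordinates, with uniform estimates. The form $\ph$ is parallel, so it is smooth too.
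\end{proof}

Let $W$ be the resulting manifold, with one point added at $u=0$. The function $\ell$ changes by a bounded factor on balls of radius $c\ell$, so it is bounded on bounded sets. Since $\ell^2\asymp u$, the space $W$ is complete. Its orbit structure is that of $\cC$, so its smooth part is $\R\times\CP^3$.

\subsection{Asymptotics}

We pass from the barriers to derivative estimates by Savin's theorem~\cite{Sa}. Consider a degenerate elliptic equation which is smooth and uniformly elliptic near the $2$-jet of a given solution. The theorem says that any solution sufficiently $C^0$-close to the given one is $C^{2,\alpha}$-close to it in the interior. By Schauder theory the estimate is then linear in the $C^0$ distance.

Put $\epsilon=1$ for small $u$ and $\epsilon=1/u$ for large $u$. In the latter case we restrict to $\sigma\ge u^{1/2}$. Near a given point, rescale $\sigma$ by its value, $a$ by $(\epsilon u\sigma)^{1/2}$, and $U$ by $\epsilon\sigma^3$. By~\eqref{m2}, on a box of fixed size the area integrand $mX^{-1/2}\sigma^2$ becomes uniformly smooth and uniformly concave in $\nabla U$, near the $1$-jet of $X_1-X_0$ or of the smoothed $U_*$ respectively. For boxes meeting $v=0$ we rescale $(p,v)$ instead. The smoothed $U_*$ solves the rescaled equation up to $O(u^{-1/2})$, so on a small disc it is that close to an exact solution. Therefore, in the rescaled $C^{2,\alpha}$ norms,
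\begin{equation}\label{savin}
X-X_1=O(u^{\delta_0})\quad(u\to0),\qquad\qquad U-U_*=O(u^{-1/10})\quad(u\to\infty).
\end{equation}
In the second estimate $U_*$ is smoothed. The constant $c$ of Proposition~\ref{exist} is negligible there, because $\sigma\ge u^{1/2}$.

\begin{proof}[Proof of Theorem~\ref{model}]
\emph{The singular point.} Identify $W$ with $\cC$ using $(\sigma,a)$. The first estimate in~\eqref{savin} holds uniformly as $\sigma\to0$. By Proposition~\ref{reduction} it gives $|\ph_W-\ph_{\cC}|\lesssim u^{\delta_0}$. Near the singular orbits, $\sigma=(2(p-|v|))^{1/2}$ and $a=v/\sigma$ are smooth functions, determined by $\ps$ and the Killing fields. So by Lemma~\ref{axis} the identification has bounded derivatives of all orders at scale $\ell$. Interpolation now shows that the singularity is conical.

\emph{The shells.} Let $t$ be the signed arclength from $v=0$ along the level curve $r=2R$. Extend it to be constant on the gradient lines of $x$. We use the coordinates $(t,x)$ to identify a region of $W$ with $\cA_R$. In them,
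\[
g=\frac{dx^2}{s^2(1+n_2^2)}+J^2dt^2 ,
\]
and the derivative of $\log J$ along the gradient lines is $\dv(N_2/|N_2|)$.

Suppose first that $\sigma\ge u^{1/2}$. By~\eqref{savin} and~\eqref{m2},
\[
(sn_2)^2=\tfrac32m_*^2\,(1+O(u^{-1/10})),\qquad (sn_0,sn_1)=(u,a)+O(u^{2/5}).
\]
Thus $n_2\lesssim1/\ell$ and $J=1+O(\ell^{-2})$. Along a level curve of $X_0$ we have $dv=u\sigma\,da/(u+a)$. So the formula for $g$ shows that arclength on $r=2R$ is
\[
|dt|=\big(1+O(R^{-1/5})\big)\frac{\sigma^2\,|da|}{xm}=\big(1+O(R^{-1/5})\big)|da| .
\]
The gradient lines of $x$ are tangent to $X_p\partial_p-X_v\partial_v$. Along them $|da/d\sigma|\lesssim u^{-1/10}\sigma^{-1/2}+u^{-1}$, and $u\lesssim R^2$ on the shell. Hence $a=\pm t+O(R^{4/5})$ throughout. We change the sign of $\omega_0$ if necessary to make the sign positive.

Since $X=X_0(1+O(\ell^{-2}))$, the data $g$, $s$ and $(n_0,n_1)$ agree with those of $\R\times C_t$ up to $O(R^{4/5}\ell^{-2})$. The remaining component $n_2$ is $O(1/\ell)$, which is $O(\vartheta\ell/R)$. This gives~\eqref{Wad} in this region.

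Where $r^2\ge R$, we have $|n_2|=r/(2s)+O((R^{-1/10}+\vartheta)\vartheta)$. To first order in $(n_1,n_2)$, the forms~\eqref{forms} differ from those of $\R\times C$ only by $dy\w\omega_0$ and its dual. Here $dy=t\,dt-\frac r2dr$ to the same accuracy, the relative sign being fixed by $\dv(w\nabla y)=0$. This gives~\eqref{Wlin}.

Finally suppose that $\sigma\le u^{1/2}$. Then $\vartheta\asymp1$ and $\tau\gtrsim R^{1/4}$. By Lemmas~\ref{gauss} and~\ref{axis}, both $\log\ell$ and $\log J$ change by $O(R^{-1/8})$ along the remaining part of each gradient line. So~\eqref{Wad} holds pointwise here too. Near the singular orbits, interpolation with the bounded geometry supplies the H\"older seminorms, after decreasing $\e_1$.
\end{proof}

\section{The twisted connected sum}\label{sec5}

In this section we prove Theorem~\ref{tcs}.

\subsection{The building blocks}

Let $\mathcal Q\subset\CP^4$ be the quadric cone $x_1^2=x_2^2+x_3^2+x_4^2$. The reflection $j:x_1\mapsto-x_1$ exchanges its two families of planes. A generic invariant cubic cuts out a K3 surface $S_0$, which is a double cover of a cubic surface. The planes cut out elliptic classes $E_1,E_2$ in $L=H^2(S_0,\mathbb Z)$. Put $H=E_1+E_2$ and $F=E_1-E_2$.

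Let $\Lambda$ be the primitive closure of $L^j+\mathbb ZF$. It has rank $8$. So $\Lambda^\perp$ has signature $(2,12)$, and its discriminant group has at most $8$ generators. By~\cite{Ni} it contains a hyperbolic plane as a summand. Choose a primitive class $A$ in that plane with $A^2=4$, and a very general positive class $A'\in\Lambda^\perp\otimes\R$ orthogonal to $A$.

No $(-2)$-class is orthogonal to $H$, $A$ and $A'$, since it would lie in $\Lambda\subset\mathrm{Pic}(S_0)$, where $H$ is ample. So there is a hyperk\"ahler K3 surface $S$ whose three K\"ahler classes are proportional to $H,A,A'$. By the Torelli theorem, $j^*$ is induced by an isometry $j$ of $S$. Let $S_+$ and $S_-$ be the complex structures on $S$ with K\"ahler classes proportional to $H$ and $A$.

The Picard lattice of $S_+$ is $\Lambda$. The conditions of~\cite{SD} for $H$ to be very ample and for $E_1,E_2$ to be elliptic pencils exclude certain classes from the Picard lattice, so they pass from $S_0$ to $S_+$. Hence $S_+$ is the intersection of a quadric of rank four with a cubic. The fixed locus of $j$ is determined by $L^j$, by~\cite{Ni2}, and is a curve of genus four. So $j$ acts on $\CP^4$ as a reflection, and $S_+\subset\mathcal Q$ has the same form as $S_0$.

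Let $Z_+$ be the blow-up of $\mathcal Q$ along the base curve of a generic invariant pencil of cubics through $S_+$. Put $V_+=Z_+\setminus S_+$. It has one node, and $j$ reverses its holomorphic volume form. The group $H^2$ of its smooth part is spanned by $H$ and $F$, and injects into $H^2(S)$. The class $F$ is nonzero on the link of the node.

The Picard lattice of $S_-$ is $\mathbb ZA\oplus(\Lambda\cap H^\perp)$, so all degrees are divisible by $4$. By~\cite{SD}, $S_-$ is a smooth quartic surface. It is real, because $j$ is antiholomorphic on it and has fixed points. Let $Z_-$ be the blow-up of $\CP^3$ along the base curve of a real pencil of quartics through $S_-$, to be chosen later. Put $V_-=Z_-\setminus S_-$. Its group $H^2$ is spanned by $A$.

\subsection{The Calabi--Yau metrics}

By~\cite[Theorem D]{HHN}, $V_-$ has an asymptotically cylindrical Calabi--Yau metric with cross-section $S\times S^1$, for any length $2\pi/k$ of the circle. It is invariant under the real structure. The following statement for $V_+$ is analogous to the one in~\cite{Ch} for nodal quartics.

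\begin{lemma}
The variety $V_+$ has a $j$-invariant asymptotically cylindrical Calabi--Yau metric with cross-section $S\times S^1$. At the node it converges to $C$ at some rate $\mu>0$.
\end{lemma}
\begin{proof}
Take a reference metric as in~\cite[\S4]{HHN}, modified so as to equal the conifold metric near the node~\cite{AS}. On a small resolution, adding a small multiple of $F$ to its class and glueing in $C_a$ gives smooth reference metrics. As $a\to0$, their Ricci potentials are uniformly bounded and decay uniformly exponentially. They satisfy the weighted Sobolev inequality of~\cite[\S4]{HHN} with a uniform constant, because $C_a$ is asymptotically conical. So the Moser iteration given there bounds the potentials of the Ricci-flat metrics uniformly.

Apply the Chern--Lu inequality to the map to $V_+$, with a metric induced near the node by an embedding. This gives uniform estimates away from the node. The proof of exponential decay in~\cite{HHN} is then uniform too. The limit is a Ricci-flat metric on $V_+$ with bounded potential at the node.

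By Zhang's theorem~\cite{Z}, any such metric near an ordinary double point converges to $C$ at a polynomial rate, in a holomorphic chart. Integration by parts shows that the metric is unique in its class, so it is $j$-invariant. Averaging makes the chart equivariant.
\end{proof}

We fix this metric, and let $\rho$ be the coordinate along its end. We take $k$ so small that the metric converges to its cylinder faster than $e^{-8k\rho}$, and that $4k^2$ is below the first positive eigenvalue of $S$.

We need the first correction term on $V_-$. Let $z$ be a coordinate on the base of the pencil vanishing at $S_-$, so that $-k^{-1}\log|z|$ is the coordinate along the end. Trivialize the family so that, up to $O(|z|^2)$, the Ricci-flat K\"ahler forms of the fibres are constant and their holomorphic $2$-forms are $\Omega_0+z\alpha$. Here $\alpha$ is the harmonic anti-self-dual form representing the derivative of the period.

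Since $b^1(S)=0$, closedness forces the mixed terms of the K\"ahler form and of the volume form to be $O(|z|^2)$ in the cylindrical metric. So we have a reference metric which is Ricci-flat up to $O(|z|^2)$. The true metric differs from it by $i\partial\bar\partial$ of a function. By our choice of $k$, the harmonic terms in this function which are larger than $|z|^2$ are combinations of $1$, $\log|z|$, $z$ and $\bar z$. All of them are pluriharmonic. Hence, absorbing a constant into $\alpha$, the structure on $S^1\times V_-$ is
\begin{equation}\label{minus}
(\ph_\infty+\gamma_\infty,\ \ps_\infty-*\gamma_\infty)+O(|z|^{1.9}),\qquad\gamma_\infty=d\real(z\alpha).
\end{equation}
As the pencil varies, $\alpha$ ranges over a real form of the space of complex anti-self-dual classes, by Griffiths' description of the period map of quartic surfaces.

In the twisted connected sum with neck length $T$, the circle at infinity in $V_-$ becomes the circle $\R_t/\frac{2\pi}k\mathbb Z$ in $S^1\times V_+$, and $z=e^{-kT}e^{k(\rho+it)}$.

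\subsection{The obstruction along the circle}

\begin{prop}\label{mode}
For each anti-self-dual class $\alpha$ there is a coclosed primitive $(1,1)$-form $\beta$ on $V_+$, depending linearly on $\alpha$, with $(\Delta+k^2)\beta=0$ and $\beta=e^{k\rho}\alpha+O(e^{-k\rho/2})$. At the node,
\begin{equation}\label{betaexp}
\beta=\mathfrak c(\alpha)\big(\beta_0+\tfrac14k^2r^2\omega_0\big)+\beta_1+O(r^\mu),
\end{equation}
where $\beta_0=\omega_0+O(r^{-2+\mu})$ and $\beta_1=O(1)$ are closed. If $k$ is small then $\mathfrak c(F)\ne0$.
\end{prop}
\begin{proof}
Represent a suitable multiple $F_0$ of $F$ by a closed $(1,1)$-form which equals $\omega_0$ near the node and is asymptotically harmonic. Solving a scalar Poisson equation, with linear growth allowed at infinity, we add $i\partial\bar\partial$ of a function to make it primitive. This gives a closed and coclosed form $\beta_0$, which converges exponentially to $F_0$.

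We use the Friedrichs extension of $\Delta$ on primitive $(1,1)$-forms. Inverting $\Delta+k^2$ corrects a cut-off of $e^{k\rho}\alpha$ to a solution $\beta$. The only indicial root at $-2$ is the double root belonging to $\omega_0$, and the logarithmic solution has infinite energy. So $\beta=\mathfrak c\,\omega_0+O(r^{-2+\mu})$.

The $1$-form $d^*\beta$ decays at infinity and is annihilated by $\Delta+k^2$. It is bounded at the node, because there are no harmonic $1$-forms with rate in $(-4,0]$. So it vanishes by the Bochner formula.

By Lemma~\ref{rates}, applied to the form and its derivative, a coclosed harmonic $2$-form on $C$ with rate in $(-2,0]$ is closed and has rate $0$. Also $\Delta(r^2\omega_0)=-4\omega_0$. Expanding $\beta-\mathfrak c\beta_0$ therefore gives~\eqref{betaexp}, after decreasing $\mu$.

Now take $\alpha=F_0$ and write $\beta=2\cosh(k\rho)\beta_0+\beta'$, with $\rho$ extended to be constant near the node. Then $(\Delta+k^2)\beta'$ is $k^2$ times an exponentially decaying form which is uniformly bounded in $L^2$. Let $\|\cdot\|_*$ be an $L^2$ norm with a small exponentially decaying weight, and let
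\[
\mathcal E=\|d\beta'\|^2+\|d^*\beta'\|^2+k^2\|\beta'\|^2 .
\]
Integration by parts gives $\mathcal E\lesssim k^2\|\beta'\|_*$.

We claim that $\|\beta'\|_*^2\lesssim\mathcal E/k$. On the end, the square of the norm on a cross-section is bounded by a multiple of $\|\beta'\|\,\|\nabla\beta'\|$. So if the claim failed as $k\to0$, normalized forms would converge to a nonzero closed and coclosed $2$-form decaying at infinity. Such a form is exact, because $H^2$ injects into $H^2(S)$, and so it vanishes. This proves the claim. Hence $\|\beta'\|_*\lesssim k$, and $\mathfrak c(F_0)\to2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tcs}]
Fix $k$ small enough for Proposition~\ref{mode}. Then choose a generic real pencil for $Z_-$. Since $\mathfrak c$ is a nonzero complex linear functional, $\mathfrak c(\alpha)\ne0$. Let $M_T$ be the twisted connected sum. The maps $(t,\cdot)\mapsto(-t,j(\cdot))$ on $S^1\times V_+$ and the real structure of $V_-$ fit together to give $\iota$.

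On $S^1\times V_+$ put $\gamma=e^{-kT}d\real(e^{ikt}\beta)$. This is the derivative of a harmonic coclosed form in $\Omega^2_{14}$, so it is closed, coclosed and in $\Omega^3_{27}$. The pair $(\ph_++\gamma,\ps_+-*\gamma)$ has error $O(e^{-3kT/2})$ for $\rho\le T/4+1$, away from the circle.

Near $\rho=T/4$ this pair differs from~\eqref{minus} by $O(e^{-9kT/8})$. The difference has primitives of the same size, obtained by integrating the decaying terms from infinity on each side. Cutting these off defines $(\ph_T,\ps_T)$ and proves i).

By~\eqref{betaexp}, $\gamma$ has the form stated in ii), with $a$ a nonzero sinusoid of frequency $k$ and amplitude comparable to $e^{-kT}$. Since $\iota^*\gamma=-\gamma$, while $dt\w\omega_0$ is $\iota$-invariant, $a$ is odd. Translating $t$ by $\pi/k$ if necessary makes $\kappa$ positive.

Finally, a class in $H^2(M_T\setminus S^1)$ restricts on $S$ to both $\langle H,F\rangle$ and $\langle A\rangle$, hence to zero. So it vanishes on the smooth part of $V_+$, which proves iii).
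\end{proof}

\section{Proof of the linear estimate}\label{sec6}

In this section we prove Theorem~\ref{linear}. We begin with vanishing results on the model spaces. On $\R\times C$ we let $d$ be the distance to the origin.

\begin{lemma}\label{liouville}
A closed and coclosed $3$-form $\gamma$ vanishes in each of the following cases.
\begin{enumerate}[i)]
\item It is defined on $\R\times C_a$, where $a$ may be zero, and $|\gamma|\lesssim\ell^{-2-\e}$.
\item It is defined on $\R\times C$, with $\iota^*\gamma=-\gamma$ and $|\gamma|\lesssim(d+d^{-3/2})\,r^{-2-\e}$.
\item It is defined on $W$, with $\iota^*\gamma=-\gamma$, $|\gamma|\lesssim d^{-1}$ for $d\le1$, and $|\gamma|\lesssim d\,\ell^{-2-\e}$ for $d\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In cases i) and ii) write $\gamma=\gamma_3+dt\w\gamma_2$. The equations are $d\gamma_3=d^*\gamma_2=0$ and $\partial_t\gamma=D\gamma$, where $D(\gamma_3,\gamma_2)=(d\gamma_2,d^*\gamma_3)$ is formally self-adjoint.

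Convolve $\gamma$ in $t$ with a function whose Fourier transform is smooth and compactly supported away from $0$. The result $\tilde\gamma$ is a $t$-derivative of arbitrarily high order, so by interior estimates it decays faster than any power of $r$. Near the vertex of $C$, it and its $t$-derivatives are $O(r^{-5/2-\e})$. By Lemma~\ref{rates} this improves to $O(r^{-2})$, so we may integrate by parts on the slices.

It follows that $\|\tilde\gamma(t)\|^2_{L^2}$ is log-convex in $t$. It has polynomial growth, so it is constant, and $\partial_t\tilde\gamma=0$. Hence $\tilde\gamma=0$. Therefore $\gamma$ is a polynomial in $t$, of degree $0$ in case i) and at most $1$ in case ii).

In case i), $\gamma_2$ and $\gamma_3$ are closed and coclosed. On $C$ they vanish by Lemma~\ref{rates}. On $C_a$ with $a\neq0$, the same lemma and $H^3(C_a)=0$ show that they lie in $L^2$. They vanish because the $L^2$ cohomology of $C_a$ in degrees $2$ and $3$ is zero, as $H^2_c(C_a)=H^3(C_a)=0$; see~\cite{Lo}.

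In case ii), the coefficient of $t$ vanishes by i). So $\gamma$ is independent of $t$, and is $O(r^{-2-\e})$ as $r\to0$ and $O(r^{-1-\e})$ as $r\to\infty$. By Lemma~\ref{rates} it is a multiple of $dt\w\omega_0$. This form is $\iota$-invariant, so $\gamma=0$.

In case iii), we first claim that $|\gamma|\lesssim d^{-3/2}\ell^{-2-\e}$ for $d\ge1$. If not, the supremum of $|\gamma|/\big((d^{-3/2}+\lambda d)\ell^{-2-\e}\big)$ tends to infinity as $\lambda\to0$, and is almost attained at points tending to infinity. Rescale by $\ell$ at these points and normalize $\gamma$. By~\eqref{Wad}, we obtain a nonzero limit as in i) if $\ell/d\to0$, and as in ii) otherwise. This proves the claim.

Now $\gamma$ is exact, since $H^3(\CP^3)=0$. The form $*\gamma$ is exact because of the bound near the singular point. So in Stokes' Theorem for $\int\gamma\w*\gamma$, cut off in the shell $\cA_R$, we may use any primitive of $\gamma$ on that shell. With the primitive of Lemma~\ref{poincare}, the boundary term is at most a multiple of
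\[
\int_{\cA_R}R^{-3}\ell^{-4-2\e}\lesssim R^{-2\e}.
\]
Letting $R\to\infty$ gives $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
For each function $h$ in Lemma~\ref{rates} ii), there is a function $\tilde h$ near the singular point of $W$ which is asymptotic to $h$ and has constant Laplacian. The form $\Lie_{\nabla\tilde h}\ph$ is closed. It is also coclosed, because its $\Omega^3_7$ part vanishes and its $\Omega^3_1$ part is constant. Let $\mathcal V$ be the finite-dimensional space of cut-offs of the $\iota$-invariant fields $\nabla\tilde h$, on the two copies of $W$ in $M$. We give it a fixed norm on $W$, weighted by $\kappa^{1+\e}$.

Given $\zeta\in\mathcal B$, let $\xi'$ be its $L^2$-orthogonal projection to the closure of the derivatives of compactly supported $2$-forms. Then $d\xi'=0$ and $d^*(\xi'-\zeta)=0$. Also
\[
\|\xi'\|_{L^2}\le\|\zeta\|_{L^2}\lesssim T^{1/2}\|\zeta\| ,
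\]
because $\varpi$ is uniformly square integrable near the circle. Forms in $L^2$ have rates greater than $-7/2$ at the singular points. So if $\delta$ is small, Lemma~\ref{rates} ii) gives a unique $V\in\mathcal V$ such that $\xi=\xi'-\Lie_V\ph$ lies in $\mathcal B$. We put $P\zeta=\xi$. It remains to prove that
\begin{equation}\label{apriori}
\|\xi\|+\|V\|\lesssim\|\zeta\|+\|\xi'\|_{L^2}
\end{equation}
uniformly in $T$.

Suppose not. By the Schauder estimates there is a sequence $T\to\infty$ along which $\sup|\xi|/\varpi+\|V\|=1$ and the right hand side of~\eqref{apriori} tends to zero.

First rescale by $\kappa^{-1}$ about either singular point. The normalized forms $\xi'$ converge to a form on $W$ as in Lemma~\ref{liouville} iii), which must vanish. No nonzero $V\in\mathcal V$ has $\Lie_V\ph=O(d^\delta)$, so $\|V\|\to0$. Also $|\xi|/\varpi\to0$ wherever $d\asymp\kappa$.

Hence there are points at which $|\xi|/\varpi\ge\frac12$. Rescale by $\ell$ at these points and normalize. After passing to a subsequence, $\xi$ converges to a nonzero closed and coclosed form, and one of the following holds.
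\begin{enumerate}[a)]
\item $\ell$ stays bounded below. This contradicts $\|\xi'\|_{L^2}\to0$.
\item $\ell/d\to0$. The limit is as in Lemma~\ref{liouville} i).
\item $\ell\asymp d$, with $d\to0$ and $d/\kappa\to\infty$. The limit is as in Lemma~\ref{liouville} ii).
\item $d/\kappa\to0$. The limit is defined on $\cC$ and bounded by $d^\delta$. It vanishes, since $\delta$ is not the rate of a closed and coclosed form.
\end{enumerate}
Each case is impossible, so~\eqref{apriori} holds.
\end{proof}

\end{document}
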